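\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\eps}{\epsilon}
\newcommand{\F}{\mathbf{F}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\bG}{\mathbf{G}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\fpr}{fpr}
\DeclareMathOperator{\SCl}{SCl}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\title[Babai's conjecture with one random generator]{Babai's conjecture for classical groups over all finite fields with one random generator}
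\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G=\SCl_n(q)$ be a quasisimple classical group with $n$ large and $q$ arbitrary. Let $S\subseteq G$ be any set such that the orbits of $\langle S\rangle$ on projective space have average size at least $(nq)^C$. We prove that adjoining one random element to $S$ almost surely gives a Cayley graph of diameter $(n\log q)^{O(1)}$. Consequently Babai's conjecture holds for almost all pairs of elements of every large finite simple group, and for every generating set of a simple group of Lie type once a random element is adjoined.
\end{abstract}

\maketitle

\section{Introduction}

For a subset $S$ of a finite group $G$, let $B_S(L)$ be the set of products of at most $L$ elements of $S\cup S^{-1}$. The diameter $\diam(G,S)$ of the Cayley graph is the least $L$ with $B_S(L)=G$, and is infinite if $S$ does not generate. Babai's conjecture \cite{BS} predicts that
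\[
 \diam(G,S)\le(\log|G|)^{O(1)}
\]
whenever $G$ is a nonabelian finite simple group and $S$ generates $G$.

For groups of Lie type of bounded rank this is a theorem of Breuillard--Green--Tao and Pyber--Szab\'o \cite{BGT,PS}. For random pairs of generators, Breuillard, Green, Guralnick, and Tao \cite{BGGT} obtained logarithmic diameter in bounded rank, and Babai and Hayes \cite{BH} proved the conjecture for alternating groups. This leaves the classical groups
\[
 \SCl_n(q)=\SL_n(q),\quad\Sp_n(q),\quad\Omega_n^{(\pm)}(q),\quad\SU_n(q)
\]
with $n$ large, where the conjectured bound is $(n\log q)^{O(1)}$. Our convention is that the natural module is always $\F_q^n$.

Eberhard and Jezernik \cite{EJ} proved that $q^C$ random elements of $\SCl_n(q)$ almost surely give diameter at most $q^2n^C$, and that three random elements of $\SL_n(p)$ give diameter $n^{O(\log p)}$ when $\log p<cn/\log^2n$. Work of Garonzi--Halasi--Somlai \cite{GHS} and Eberhard \cite{Eb} on generating sets containing a transvection extended the bound $n^{O(\log q)}$ for three random generators to all the non-orthogonal groups. More recently, Jezernik and Mi\v{s}\v{c}i\v{c} \cite{JM} proved the conjecture for generating sets of $\SL_n(q)$ containing an element of bounded support.

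We show that a single random generator is enough, in every type and uniformly in $q$. The other generators may be chosen adversarially, as long as the subgroup they generate is not very small. The \emph{support} of $g\in\SCl_n(q)$ is $\supp g=\min_{\lambda\in\overline{\F}_q}\rank(g-\lambda)$, and the \emph{average orbit size} of an action is the number of points divided by the number of orbits.

\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ with the following property. Let $G=\SCl_n(q)$ with $n\ge C$, and let $S\subseteq G$ satisfy one of these conditions:
\begin{enumerate}
\item the average orbit size of $\langle S\rangle$ on the lines of $\F_q^n$ is at least $(nq)^C$;
\item $q\ge n^C$, and $\langle S\rangle$ contains an element of support at least $C$.
\end{enumerate}
If $x\in G$ is uniformly random, then with probability at least $1-Ce^{-c\sqrt{\log(nq)}}$ the set $S\cup\{x\}$ generates $G$ and
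\[
 \diam(G,S\cup\{x\})\le(n\log q)^C.
\]
\end{theorem}

The theorem applies both to a single typical element and to an arbitrary generating set. This gives two corollaries, in which the constants are absolute and $o(1)$ refers to $|G|\to\infty$. The first settles the random-generator case of Babai's conjecture.

\begin{corollary}\label{cor:pair}
Let $G$ be a nonabelian finite simple group, and let $x,y\in G$ be uniform and independent. Then $\diam(G,\{x,y\})\le(\log|G|)^{O(1)}$ with probability $1-o(1)$.
\end{corollary}

\begin{corollary}\label{cor:any}
Let $G$ be a finite simple group of Lie type, let $S$ be any generating set, and let $x\in G$ be uniform. Then $\diam(G,S\cup\{x\})\le(\log|G|)^{O(1)}$ with probability $1-o(1)$, uniformly in $S$.
\end{corollary}

Under a stronger hypothesis the method gives the correct power of $n$.

\begin{theorem}\label{thm:sharp}
There is an absolute integer constant $C$ with the following property. Let $\tau\ge1$ be an integer, $n\ge C\tau^2$, and $M=q^{C\tau^2}$. Let $y\in G=\SCl_n(q)$ satisfy $\supp y^j\ge0.99n$ for $1\le j\le M$. If $x\in G$ is uniform, then with probability at least $1-2q^{-\tau}$,
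\[
 \diam(G,\{x,y\})\le M^2n^2.
\]
\end{theorem}

For fixed $q$ and $\tau$ this bound is $O(\log|G|)$, which is optimal, and almost every $y$ satisfies the hypothesis by \cite[Theorem~4.2]{EJ}. We do not obtain $O(\log|G|)$ uniformly in $q$, nor do we treat a single element $y$ of small order when $q<n^C$. Our bounds on the failure probability are also weaker than those of \cite{EJ}.

The proof in \cite{EJ} starts by finding an element of minimal support. We instead show directly that a ball of polylogarithmic radius has at least $|G|^{1-\eps}$ elements, by evaluating the same words at different values of the random generator.

Over small fields we compare elements $x_i=t_iz$, $1\le i\le s$, where the $t_i$ are involutions of bounded support commuting with $z$. A word in $S$ and $x_i^2$ does not depend on $i$, while each further occurrence of $x_i$ contributes one conjugate of $t_i$. By arranging these conjugates we show that the product of the sizes of the $s$ balls is at least $|G|^{s-2}$. So one ball is large, and since the $x_i$ are conditionally independent and identically distributed, nearly all are. Over large fields we compare the random generator with a specially constructed point of the algebraic group, using the polynomial method.

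\subsection*{Reader's guide}
Section~\ref{sec:prelim} fixes notation and states the character estimates we need. Section~\ref{sec:traj} shows that short words move a given tuple of vectors to many places. It adapts the method of queries and trajectories from \cite{FJRST,EJ}. Section~\ref{sec:small} contains the comparison argument for small fields. Its last step is the second moment argument of \cite[Section~6]{EJ}, which descends from \cite{BBS}. Section~\ref{sec:large} treats large fields, using the Schwartz--Zippel lemma with multiplicities \cite{DKSS}.

In Section~\ref{sec:dense} we pass from a dense ball to the whole group. The main step is a weak Bogolyubov lemma. For $\SL_n(q)$ a stronger result is due to Evra, Kindler, and Lifshitz \cite{EKL}, from whom we borrow the idea of a density increment on stabilizers. The theorems and corollaries are deduced in Section~\ref{sec:diam}.

\section{Preliminaries}\label{sec:prelim}

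Throughout, $G=\SCl_n(q)$, with $q$ odd if $G$ is orthogonal of odd dimension. We take $n$ to be large in terms of any constants already fixed. A set $Y\subseteq G$ is \emph{$\sigma$-separated} if $\supp(a^{-1}a')\ge\sigma$ for all distinct $a,a'\in Y$.

\subsection{Classical groups}
To treat all types together, we let $G$ act on a space $V$ with a nondegenerate form $f$, a function $Q$, and a subspace $Z_0$ fixed pointwise.
\begin{itemize}
\item If $G$ is orthogonal, unitary, or symplectic with $q$ odd, then $V$ is the natural module and $Z_0=0$. Here $Q(v)$ is the quadratic form, $f(v,v)$, or $0$, respectively.
\item If $G$ is linear, then $V=\F_q^n\oplus(\F_q^n)^*$, the form $f$ is the symmetric form given by the natural pairing, $Q=0$, and $Z_0=0$. In this case a \emph{vector} means an element of one of the two summands, subspaces are spanned by vectors, and isometries preserve the summands.
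\item If $G$ is symplectic with $q$ even, then $V$ is an orthogonal space of plus type and dimension $n+2$. We identify $G$ with the stabilizer in $\Omega(V)$ of a nonsingular vector spanning $Z_0$. The natural module is $Z_0^\perp/Z_0$.
\end{itemize}
Supports always refer to the natural module. If $\supp(a^{-1}a')\ge\sigma$, then every nontrivial linear combination of $a$ and $a'$ has rank at least $\sigma$ on $V$ (on each summand, in the linear case).

We use Witt's lemma in the following form: an isometry between subspaces of dimension at most $n/4$ containing $Z_0$, which is the identity on $Z_0$, extends to an element of $G$. We also use \cite[Lemma~2.1]{EJ}. If $q_0\le q$ is the number of values of $Q$, then $Q$ takes each of them
\begin{equation}\label{eq:count}
 q^m/q_0\pm q^{n/2+1}
\end{equation}
times on any affine subspace of dimension $m$.

Suppose that the values of a uniformly random $g\in G$ on a subspace $D\ge Z_0$ have been revealed. Revealing $gv$ for a vector $v\notin D$ is called a \emph{free query}.

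\begin{lemma}\label{lem:free}
For a free query with $d=\dim D\le n/10$, the following bounds hold conditionally on $g|_D$, for every $u$.
\begin{enumerate}
\item $\P(gv=u)\le q^{d+2-n}$.
\item If $T$ is a linear map of rank at least $j$ on $(gD)^\perp$, where $j\le n/10$, then $\P(Tgv=u)\le4q^{-j}$. In the linear case the rank is taken within the summand containing $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Witt's lemma, $gv$ is uniform among the vectors outside $gD$ which lie in a certain coset of $(gD)^\perp$ and have $Q$-value $Q(v)$. Both bounds follow from \eqref{eq:count}.
\end{proof}

\subsection{Characters}
Larsen and Tiep \cite[Theorem~5.5]{LT} proved that, for an absolute constant $0<c_0\le1$, every irreducible character $\chi$ of $G$ satisfies
\[
 |\chi(g)|\le\chi(1)^{1-c_0\supp(g)/n}.
\]
Moreover $\chi(1)\ge q^{n/3}$ for $\chi\ne1$ \cite{LaSe}, and there are at most $q^{2n}$ irreducible characters \cite{FG}. In particular
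\begin{equation}\label{eq:ratio}
 |\chi(g)|/\chi(1)\le q^{-c_0\supp(g)/3}\qquad(\chi\ne1).
\end{equation}
By the degree bound and Gowers's argument \cite{NP}, every $A\subseteq G$ of density at least $q^{-n/10}$ satisfies $A^3=G$. We also note that $q^{n^2/3}\le|G|\le q^{n^2}$.

\begin{lemma}\label{lem:class}
Let $\mathcal T$ be a conjugacy class of elements of support $\sigma\ge1$, and let $m\ge10n/(c_0\sigma)$. Every element of $G$ is a product of $m$ elements of $\mathcal T$, in at most $2|\mathcal T|^m/|G|$ ways.
\end{lemma}

\begin{proof}
By the Frobenius formula, the number of ways is $|\mathcal T|^m/|G|$ up to a relative error of at most $\sum_{\chi\ne1}\chi(1)^{2-10}\le q^{2n-8n/3}<1$.
\end{proof}

\section{Trajectories of words with constants}\label{sec:traj}

Two trajectories under a random element are very unlikely to meet again once they have become linearly independent. This gives the following lemma, in which the separation $\sigma$ may be much smaller than $n$.

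\begin{lemma}\label{lem:traj}
For $r\ge1$ and $0<\gamma<1$ there is $C=C(r,\gamma)$ with the following property. Let $Z_0\le D_0\le V$, and let $v=(v_1,\dots,v_r)$ be linearly independent modulo $D_0$. Let $Y$ be $\sigma$-separated, where
\[
 |Y|\ge q^C,\qquad 4(\dim D_0+r)\le\sigma\le n/C.
\]
Let $z\in G$ be uniform subject to prescribed values on $D_0$. Then
\[
 |B_{Y\cup\{z^2\}}(n)\,v|\ge q^{(r-\gamma)n}
\]
with probability at least $1-nq^{C-\sigma/2}$.
\end{lemma}

\begin{proof}
Let $\ell=\lfloor\gamma n/(1000r^2)\rfloor$. Shrink $Y$ to size $q^{O_{r,\gamma}(1)}$, keeping $|Y|^\ell\ge q^{rn}$. Consider the words
\[
 w=z^2a_\ell z^2\cdots z^2a_1z^2\qquad(a_t\in Y).
\]
We compute $wv$ one letter at a time, taking the $r$ coordinates in order. A vector to which $z$ is applied is an \emph{input}, and its image is an \emph{output}. Apart from $v_1,\dots,v_r$, each input is the image under a specified element of $Y\cup\{1\}$ of the output obtained $r$ queries earlier. The span of $D_0$ and the inputs of any two words has dimension at most $d=\gamma n/(100r)$.

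Let $u^t$ be the tuple to which $a_t$ is applied, and let $D_t$ be the span of $D_0$ and the inputs used to compute $u^t$. Call $w$ \emph{good} if, for all $t$ and all $a\in Y\setminus\{a_t\}$, these inputs together with the $2r$ vectors of $a_tu^t$ and $au^t$ are linearly independent modulo $D_0$.

\smallskip
\emph{Most words are good.} Fix $w$. For a subspace $I$ of dimension at most $n/2$, let $\mathcal E(I)$ be the event that
\begin{itemize}
\item some output lies in the span of $I$, $zD_0$, and the earlier outputs, or
\item some input other than $v_1,\dots,v_r$ lies in the span of $I$, $D_0$, and the earlier inputs.
\end{itemize}
Until this happens all queries are free, so Lemma~\ref{lem:free} gives
\[
 \P(\mathcal E(I))\le2d\,q^{n/2+d}q^{d+2-n}\le q^{-n/4}.
\]
Outside $\mathcal E(I)$, if $D$ is spanned by $D_0$ and some of the inputs, then $I\cap D\le D_0+\langle v_1,\dots,v_r\rangle$ and $I\cap zD\le zD_0$. Both intersections therefore have dimension at most $\sigma/4$.

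If $w$ is not good and $\mathcal E(0)$ does not occur, there is a nontrivial relation
\begin{equation}\label{eq:relation}
 \sum_{i=1}^r(\xi_ia_t+\xi_i'a)u_i^t\in D_t.
\end{equation}
Fix $t$, $a$, and the coefficients. Let $i$ be the last index with $(\xi_i,\xi_i')\ne0$, and put $T=\xi_ia_t+\xi_i'a$, so that $\rank T\ge\sigma$. (In the linear case restrict $T$ to the summand containing $v_i$, and take $(\ker T)^\perp$ in the other.)

Just before $u_i^t$ is revealed, $D_t$ and the other terms of \eqref{eq:relation} are known, and $z$ is known on some $D\le D_t$. The map $(zD)^\perp\to V/D_t$ induced by $T$ has rank at least
\[
 \rank T-\dim\bigl((\ker T)^\perp\cap zD\bigr)-\dim(\im T\cap D_t).
\]
If $\rank T>n/2$, this is at least $n/2-2d\ge\sigma/2$. Otherwise it is at least $\sigma/2$ unless $\mathcal E((\ker T)^\perp)$ or $\mathcal E(\im T)$ occurs. By Lemma~\ref{lem:free}(2), the probability of \eqref{eq:relation} is at most $4q^{-\sigma/2}+3q^{-n/4}$. Summing over the at most $\ell|Y|q^{2r}$ relations gives
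\begin{equation}\label{eq:good}
 \P(w\text{ is not good})\le nq^{O_{r,\gamma}(1)-\sigma/2}.
\end{equation}

\smallskip
\emph{Good words rarely collide.} Let $w\ne w'$, and let $t$ be the first index at which their constants differ. Reveal the common trajectory up to $u^t$. If $w$ is good, the next $2r$ inputs of the two words are independent modulo $D_t$. Assume they are, and call them \emph{reserved}.

For $i=1,\dots,r$ in turn, continue the two trajectories of $v_i$, one after the other. Whenever an output determines a new input, reserve that input if it is outside the span of $D_t$ and the reserved vectors. Otherwise abandon the index $i$. Only reserved vectors are queried, so all queries are free. Given the past, the index $i$ is therefore abandoned with probability at most $dq^dq^{d+2-n}\le q^{3d-n}$. If it is not abandoned, the last inputs of its two trajectories differ, so $wv_i\ne w'v_i$. Hence
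\begin{equation}\label{eq:collide}
 \P(w\text{ is good and }wv=w'v)\le q^{r(3d-n)}\le q^{-(r-\gamma/2)n}.
\end{equation}

Apply Markov's inequality to \eqref{eq:good} and \eqref{eq:collide}, noting that the pairs with $w=w'$ have proportion at most $q^{-rn}$. With the stated probability, at least half the words are good, and the pairs $(w,w')$ with $w$ good and $wv=w'v$ have proportion at most $\frac14q^{-(r-\gamma)n}$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\section{Small fields: perturbing the random generator}\label{sec:small}

The next proposition holds for every $q$. It is useful when we can afford a separated set of size $q^C$.

\begin{proposition}\label{prop:small}
For every $0<\eps<1$ there is $C=C(\eps)$ with the following property. Let $\tau\ge1$ be an integer such that $\sigma=C(\tau^2+\log_qn)\le n/C$. Let $Y$ be $\sigma$-separated with $|Y|\ge q^{C\tau^2}$. If $x\in G$ is uniform, then with probability at least $1-q^{-\tau}$,
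\[
 |B_{Y\cup\{x\}}(Cn^2)|\ge|G|^{1-\eps}.
\]
\end{proposition}

Put
\[
 s=\lceil2/\eps\rceil,\quad r=4s,\quad\gamma=c_0/100,\quad m=\lceil10n/c_0\rceil,\quad L=m(2n+5).
\]
Let $k=C_1\tau$, where the integer $C_1$ is large in terms of $s$, and take $C$ large in terms of $C_1$. Call $x\in G$ \emph{rich} if $|B_{Y\cup\{x\}}(L)|\ge|G|^{1-\eps}$.

\subsection{Elements with a common square}
Let $W\le Z_0^\perp$ be an orthogonal sum of $k$ hyperbolic planes. The pointwise stabilizer $G_W$ of $W^\perp$ is a classical group on $W$. It contains a copy of $\SL_2(q)$ acting only on the sum $W_0$ of two of the planes. Fix an involution $t_0$ in this copy, and let $\mathcal T$ be its conjugacy class in $G$.

Choose $z$ uniformly in the pointwise stabilizer of $W$. Independently choose $s$ uniform $G_W$-conjugates $(t_i,W_i)$ of the pair $(t_0,W_0)$. Finally conjugate all these data, including $W$, by an independent uniform $g\in G$, keeping the same names. Set $x_i=t_iz$. Since $t_i$ commutes with $z$,
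\begin{equation}\label{eq:square}
 x_1^2=\dots=x_s^2=z^2.
\end{equation}

\begin{lemma}\label{lem:rich}
The probability that $x_1$ is not rich is at most $q^{-\tau-3}$.
\end{lemma}

\begin{proof}
Fix $a_0=a^{-1}a'$ with $a,a'\in Y$ distinct. We claim that the following all hold with probability at least $1-q^{-(\tau+3)s}$:
\begin{enumerate}
\item the sum $W_1+\dots+W_s$ is direct;
\item $a_0W\cap(W+Z_0)=0$;
\item $|B_{Y\cup\{z^2\}}(n+2)\,v|\ge q^{(r-\gamma)n}$, where $v$ is a basis of $W_1+\dots+W_s$.
\end{enumerate}
Nonzero vectors of $W$ have $G_W$-orbits of size at least $q^{k-2}$, so (1) fails with probability at most $q^{O(s)-k}$.

For (2), fix vectors $0\ne u\in W$ and $u'\in W+Z_0$ before conjugation by $g$. The probability that $a_0gu=gu'$ is at most $4q^{1-\sigma}$. This follows from Lemma~\ref{lem:free}(2) with $T=a_0-\lambda$ if $u'\in\lambda u+Z_0$, and from Lemma~\ref{lem:free}(1) if there is no such $\lambda$. So (2) fails with probability at most $q^{O(k)-\sigma}$.

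Given (1) and (2), apply Lemma~\ref{lem:traj} to $D_0=W+Z_0$ and the tuple $a_0v$. It shows that (3) fails with probability at most $nq^{C(r,\gamma)-\sigma/2}$. The claim follows from the choice of $C_1$ and $C$.

Assume (1)--(3). We will show that some $x_i$ is rich. Let $\mathbf t=(t_1,\dots,t_s)$, let $\mathbf t^G$ be its orbit under simultaneous conjugation, and let $e\le4$ be the rank of $t_0-1$ on $V$. An element $t\in\mathcal T$ is determined by $I=\im(t-1)$ and a linear map $V/I^\perp\to I$, so $|\mathcal T|\le q^{en+O(1)}$. On the other hand $\mathbf t$ determines the $es$-dimensional space $\sum_i\im(t_i-1)$, so $|\mathbf t^G|\ge q^{esn-O(s^2)}$ by Lemma~\ref{lem:free}(1).

An element fixing $v$ centralizes $\mathbf t$, so $hv\mapsto h\mathbf th^{-1}$ is a well-defined map $Gv\to\mathbf t^G$, with fibres of equal size. Since $|Gv|\le q^{r(n+2)}$, property (3) provides a set $\mathcal B\subseteq B_{Y\cup\{z^2\}}(n+2)$ on which $b\mapsto b\mathbf tb^{-1}$ is injective, with
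\[
 |\mathcal B|\ge q^{-\gamma n-2r}|\mathbf t^G|\ge q^{-2\gamma n}|\mathcal T|^s.
\]

For $(b_1,\dots,b_m)\in\mathcal B^m$ define
\[
 \omega(\xi)=b_1\xi b_2\xi\cdots b_m\xi,\qquad h_j=b_1zb_2z\cdots b_{j-1}zb_j.
\]
By \eqref{eq:square}, $\omega(x_i)\in B_{Y\cup\{x_i\}}(L)$ for every $i$. Moreover
\begin{equation}\label{eq:key}
 \bigl(\omega(x_i)\,\omega(z)^{-1}\bigr)_{i=1}^s=(h_1\mathbf th_1^{-1})(h_2\mathbf th_2^{-1})\cdots(h_m\mathbf th_m^{-1})\in G^s.
\end{equation}
The sequence of $m$ factors on the right determines $b_1,b_2,\dots,b_m$ successively. By Lemma~\ref{lem:class}, applied in each coordinate, at most $(2|\mathcal T|^m/|G|)^s$ such sequences have a given product. So \eqref{eq:key} takes at least
\[
 2^{-s}q^{-2\gamma nm}|G|^s\ge|G|^{s-1}
\]
values, where we used $2\gamma nm\le2n^2/9$. There are at most $|G|$ possibilities for $\omega(z)$. Therefore
\[
 \prod_{i=1}^s|B_{Y\cup\{x_i\}}(L)|\ge|G|^{s-2},
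\]
and some $x_i$ is rich.

Conditionally on $g$ and $z$, the $x_i$ are independent and identically distributed. By Jensen's inequality,
\[
 \P(x_1\text{ is not rich})^s\le\P(\text{no }x_i\text{ is rich})\le q^{-(\tau+3)s}.\qedhere
\]
\end{proof}

\subsection{Passing to the uniform distribution}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
Let $\nu$ be the density of $x_1$ with respect to the uniform probability measure on $G$. It is a class function. Let $\pi$ be the permutation character of $G$ on the orbit of $W$.

Given $W$ and $t_1$, the element $x_1$ is uniform on a coset of the pointwise stabilizer of $W$ inside the setwise stabilizer, and the index of the one in the other is at most $q^{4k^2}$. Hence $\nu\le q^{4k^2}\pi$. The number $\langle\pi,\pi\rangle$ counts orbits on pairs of subspaces, so it is at most $q^{O(k^2)}$ by Witt's lemma. Thus $\langle\nu,\nu\rangle\le q^{O(k^2)}$.

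For uniform $x$, put $F(x)=|Y|^{-1}\sum_{a\in Y}\nu(ax)$. Then $\E F=1$. By orthogonality of characters and \eqref{eq:ratio}, the variance of $F$ is
\[
 \sum_{\chi\ne1}\frac{|\langle\nu,\chi\rangle|^2}{|Y|^2}\sum_{a,a'\in Y}\frac{\chi(a^{-1}a')}{\chi(1)}
 \le q^{O(k^2)}\bigl(|Y|^{-1}+q^{-c_0\sigma/3}\bigr)\le q^{-\tau-3}.
\]
Let $F'(x)$ be the contribution to $F(x)$ of those $a$ for which $ax$ is not rich. Lemma~\ref{lem:rich} says that $\E F'\le q^{-\tau-3}$. So $F>1/2>F'$ with probability at least $1-6q^{-\tau-3}\ge1-q^{-\tau}$. In that event some $ax$ is rich, and $B_{Y\cup\{ax\}}(L)\subseteq B_{Y\cup\{x\}}(2L)$.
\end{proof}

\section{Large fields: specializing the random generator}\label{sec:large}

\begin{proposition}\label{prop:large}
For every $0<\eps<1$ there is $C=C(\eps)$ with the following property. Let $n\ge C$ and $q\ge n^C$, and let $y\in G$ satisfy $\supp y>200$. If $x\in G$ is uniform, then with probability at least $1-q^{-\eps/10}$,
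\[
 |B_{\{x,y\}}((n\log q)^C)|\ge|G|^{1-\eps}.
\]
\end{proposition}

Let $K=\overline{\F}_q$, of characteristic $p$. Let $\bG=\SL_n$, $\Sp_n$, or $\SO_n$ be the connected algebraic group over $K$ corresponding to $G$, and put $N=\dim\bG$. Then $G$ has index at most $2$ in $\bG(\F_{q_1})$ for a suitable rational structure, where $q_1=\sqrt q$ in the unitary case and $q_1=q$ otherwise. We have $q_1^N/4\le|G|\le q_1^N$.

Fix $y$ and positive integers $L,d$. For $x\in\bG$, let $\rho(x)$ be the rank of the matrix
\[
 \bigl(P(w(x,y))\bigr)_{w,P},
\]
where $w$ runs over the words of length at most $L$, and $P$ over the monomials of degree at most $d$ in the $n^2$ matrix entries. Words with equal values give equal rows, so $|B_{\{x,y\}}(L)|\ge\rho(x)$.

\subsection{The rank at a random point}

\begin{lemma}\label{lem:rank}
For every $x_0\in\bG$, a uniform $x\in G$ satisfies $\rho(x)\ge\rho(x_0)/2$ with probability at least $1-2dLN/q_1$.
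\end{lemma}

\begin{proof}
Take a long root subgroup $\{1+\alpha e:\alpha\in K\}$ defined over $\F_{q_1}$, with $e^2=0$ and $1+\alpha e\in G$ for $\alpha\in\F_{q_1}$. Its $G$-conjugates generate a closed connected subgroup, defined over $\F_{q_1}$ and containing $G$. A connected group of dimension less than $N$ has at most $(q_1+1)^{N-1}<|G|$ rational points \cite[Lemma~3.5]{Nori}, so this subgroup is $\bG$. Increasing the dimension one factor at a time, we find $G$-conjugates $e_i$ of $e$ such that
\[
 \Phi(\alpha)=(1+\alpha_1e_1)\cdots(1+\alpha_Ne_N)
\]
has dense image in $\bG$.

Let $R=\rho(x_0)$, and choose an $R\times R$ submatrix $A(x)$ which is invertible at $x_0$. For any $x\in G$, the polynomial $\det A(x\Phi(\alpha))$ is nonzero and has degree at most $RdLN$. Its order of vanishing at $\alpha$ is at least the corank of $A(x\Phi(\alpha))$.

By \cite{DKSS}, the average order of vanishing on $\F_{q_1}^N$ of a nonzero polynomial over $K$ is at most its degree divided by $q_1$. If $x\in G$ and $\alpha\in\F_{q_1}^N$ are uniform and independent, then $x\Phi(\alpha)$ is uniform. So the expected corank of $A(x)$ is at most $RdLN/q_1$. Apply Markov's inequality.
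\end{proof}

\subsection{A point of large rank}

\begin{lemma}\label{lem:move}
If $\supp y>2k$, there is a $k$-dimensional $A\le K^n$ with $A\cap yA=0$. Conversely, the existence of such an $A$ implies $\supp y\ge k$.
\end{lemma}

\begin{proof}
Suppose that $A$ is maximal with $A\cap yA=0$, and that $\dim A<k$. Then the maps $K^n\to K^n/(A+yA)$ induced by $1$ and $y$ take linearly dependent values at every point. They have rank at least $2$, so they are proportional. Hence $\rank(y-\lambda)<2k$ for some $\lambda$, a contradiction. For the converse, every $y-\lambda$ is injective on $A$.
\end{proof}

\begin{lemma}\label{lem:special}
If $\supp y>200$, there are $x_0\in\bG$ and $L\le(n\log q)^{O(1)}$ such that $\rho(x_0)\ge(d/N)^{N-O(n)}$ whenever $N\le d<q$.
\end{lemma}

\begin{proof}
Work in the natural module over $K$. If $\bG=\SL_n$, work in $K^n\oplus(K^n)^*$ with the conventions of Section~\ref{sec:prelim}. Suppose $v,v'$ span a totally singular plane, with one in each summand if $\bG=\SL_n$. Put
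\[
 e_{v,v'}(u)=f(u,v')v\pm f(u,v)v',
\]
with the plus sign in the symplectic case only. Then $1+Ke_{v,v'}$ is a root subgroup.

By Lemma~\ref{lem:move} there is a subspace $A$ of dimension $100$ (in each summand) with $A\cap yA=0$. Choose independent $v,v',u,u'\in A$ which, together with their images under $y$, span a totally singular space. If $\bG=\SL_n$, take $v,u$ in the first summand and $v',u'$ in the second. This is possible because each successive vector has to satisfy at most eleven homogeneous equations. The planes
\[
 E_0=\langle v,v'\rangle,\quad E_1=yE_0,\quad E_2=\langle u,u'\rangle,\quad E_3=yE_2
\]
are independent. Extend their bases to a hyperbolic basis with dual planes $E_i'$, and let $V_1$ be the orthogonal complement of $\sum_{i\le2}(E_i+E_i')$. Then $E_3\le V_1$. Write $e_0=e_{v,v'}$, $e_1=e_{yv,yv'}$, and $e_3=e_{yu,yu'}$.

Let $D=\lceil\log_2q\rceil$. At most $D^3$ primes divide $p\prod_{0<i<D}(p^i-1)$, so some prime $M$ with $n^5<M\le(n\log q)^{O(1)}$ does not. Every primitive $M$th root of unity then has degree at least $D$ over $\F_p$. Fix one, say $\lambda$. Let $\kappa\in\{3,4\}$ be prime to $p$, and let $\theta\in\SL_2(K)$ have order $\kappa$ and send the first basis vector to the second.

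Let $t\in\bG$ act as $\lambda\theta$ on each of $\langle yv,u\rangle$ and $\langle yv',u'\rangle$, contragrediently on $E_1'+E_2'$, and trivially on the orthogonal complement of $E_1+E_2+E_1'+E_2'$.

Next take a maximal torus in the classical group on $V_1$. Let $\Sigma$ be its set of roots $\varepsilon_i-\varepsilon_j$ (for $\SL$) or $\pm\varepsilon_i\pm\varepsilon_j$ (otherwise), with $i\ne j$. Then $N'=|\Sigma|=N-O(n)$. The conjugates of $e_3$ under this group form an irreducible variety containing a root vector for each root in $\Sigma$. So, after conjugating the torus, we may assume that $e_3$ has a nonzero component of every weight in $\Sigma$.

A random $M$-torsion element of the torus fails to separate the roots in $\Sigma$ with probability at most $n^4/M<1$. Choose one, $h$, which separates them. Then the matrices
\[
 e^{(j)}=h^je_3h^{-j}\qquad(0\le j<N')
\]
are linearly independent.

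Set $x_0=(1+e_0)th$. The three factors commute, so $x_0^{\kappa M}=1+\kappa Me_0$, and $y$ conjugates this element to $1+\kappa Me_1$. Conjugation by $x_0^\kappa$ multiplies $e_1$ by the primitive $M$th root of unity $\zeta=\lambda^{2\kappa}$. Thus the $2^D$ distinct elements
\[
 1+\kappa M\Bigl(\sum_{0\le i<D}\delta_i\zeta^i\Bigr)e_1\qquad(\delta_i\in\{0,1\})
\]
are words of length $O(DM)$ in $x_0,y$. Conjugation by $x_0^jyx_0$ sends $e_1$ to $\lambda^2e^{(j)}$. Hence there are $\Lambda\subseteq K$ with $|\Lambda|\ge q$ and $L\le(n\log q)^{O(1)}$ such that
\[
 \Psi(\alpha)=\prod_{0\le j<N'}(1+\alpha_je^{(j)})\in B_{\{x_0,y\}}(L)\qquad\text{for all }\alpha\in\Lambda^{N'}.
\]

Choose affine functions $l_j$ of the matrix entries such that $l_j(\Psi(\alpha))$ equals $\alpha_j$ plus terms of higher degree. The monomials of degree at most $d$ in the $l_j$ pull back to linearly independent polynomials in $\alpha$. These have degree at most $d<|\Lambda|$ in each variable, so they remain independent on $\Lambda^{N'}$. Therefore $\rho(x_0)\ge\binom{N'+d}{N'}\ge(d/N)^{N'}$.
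\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:large}]
Take $d=\lfloor q_1^{1-\eps/4}\rfloor$. For $C$ large, Lemma~\ref{lem:special} gives $\rho(x_0)\ge2q_1^{(1-\eps)N}\ge2|G|^{1-\eps}$, and we have $2dLN/q_1\le q^{-\eps/10}$. Apply Lemma~\ref{lem:rank}.
\end{proof}

\section{Dense subsets}\label{sec:dense}

Call a subspace $Z$ \emph{small} if $Z_0\le Z\le V$ and $\dim Z\le n/100$. Write $G_{(Z)}$ for its pointwise stabilizer.

\subsection{Obtaining a large stabilizer}

\begin{proposition}\label{prop:dense}
There is an absolute constant $\eps>0$ with the following property. If $1\in B=B^{-1}\subseteq G$ and $|B|\ge|G|^{1-\eps}$, then $B^{O(1)}\supseteq G_{(Z)}$ for some small $Z$.
\end{proposition}

\begin{proof}
Let $\alpha=q^{-\eps n^2}$. For a subgroup $H$ put $\alpha(H)=\max_g|B\cap gH|/|H|$. This quantity does not decrease on passing to a subgroup, so $\alpha(H)\ge\alpha$. If $g\in B$ lies in an optimal coset, then $g^{-1}B\cap H$ is a subset of $B^2$ of density $\alpha(H)$ in $H$.

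\smallskip
\emph{Step 1: a density increment.} Choose dual totally singular subspaces $E,E'\le Z_0^\perp$ of dimension at least $n/2-1$. In the linear case take instead independent subspaces of $\F_q^n$ of dimension $\lfloor n/2\rfloor$, fix a complement to their sum, and identify $E'$ with $E^*$. Embed $\SL(E)$ in $G$, acting contragrediently on $E'$ and trivially on the complement.

Among decompositions $E=E_1\oplus E_2$, choose one maximizing
\[
 \alpha(\SL(E_1))\,q^{-n\dim(E_2)/20},
\]
where $\SL(E_1)$ acts trivially on $E_2$. Then $\dim E_2\le20\eps n$. Replace $E$ by $E_1$, and $E'$ by the annihilator of $E_2$. Put $m=\dim E$ and $H=\SL(E)$, and let $\mu$ be the uniform measure on a set $g^{-1}B\cap H\subseteq B^2$ as above.

Write $h^*$ for the transpose of $h\in H$, or the conjugate transpose in the unitary case. Let $v_1,\dots,v_j$ be independent column vectors, with $j\le m/10$. The conditions $h^*v_i=v_i'$, if consistent, define a coset of the stabilizer of $j$ independent covectors. This stabilizer has index at least $q^{j(m-1)}$ in $H$, and it contains one of the competing subgroups $\SL_{m-j}(q)$. By maximality,
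\begin{equation}\label{eq:spread}
 \mu\{h:h^*v_i=v_i'\text{ for all }i\}\le q^{jn/20-j(m-1)}\le q^{-jm/2}.
\end{equation}
The same holds with $h^{-1}$ in place of $h^*$.

The classical group $G_1$ on $E\oplus E'$ is $\SL_{2m}(q)$, $\Sp_{2m}(q)$ with $q$ odd, $\Omega^+_{2m}(q)$, or $\SU_{2m}(q)$. If $\eps$ is small, then $G_1=G_{(Z)}$ for a small $Z$. We show that $G_1\subseteq B^{O(1)}$.

\smallskip
\emph{Step 2: the unipotent radicals.} Let $U^+,U^-\le G_1$ consist of the block matrices $\begin{psmallmatrix}1&X\\0&1\end{psmallmatrix}$ and $\begin{psmallmatrix}1&0\\X&1\end{psmallmatrix}$. In the four cases $X$ is arbitrary, symmetric, alternating, or skew-hermitian. The group $H$ acts on $U^+$ by $X\mapsto hXh^*$. The characters $\psi_\xi$ of $U^+$ are indexed by matrices $\xi$ of the same kind, through the pairing $\tr(\xi X)$, or $\sum_{i<j}\xi_{ij}X_{ij}$ in the alternating case. The dual action is $\xi\mapsto h^*\xi h$.

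Take $X$ uniform in $B^2\cap U^+$, and independently $h$ with law $\mu$. Then $hXh^*$ represents an element of $B^6$. Let $\eta(\xi)=\E\,\psi_\xi(hXh^*)$. By H\"older's inequality and orthogonality, for every integer $k\ge1$,
\begin{equation}\label{eq:holder}
 |\eta(\xi)|^{2k}\le\alpha^{-1}\,\P(\xi_1+\dots+\xi_k=\xi_{k+1}+\dots+\xi_{2k}),
\end{equation}
where the $\xi_i$ are independent copies of $h^*\xi h$. We claim that
\begin{equation}\label{eq:fourier}
 |\eta(\xi)|\le q^{-jm/120}\qquad(j=\rank\xi\ge1).
\end{equation}

Suppose first that $j\le m/20$, and take $k=\lfloor m/(20j)\rfloor$. If the equation in \eqref{eq:holder} holds, Sylvester's rank inequality shows that either the column spaces or the row spaces of the $\xi_i$ span at most $kj$ dimensions. Then at least $k/2$ of these $2k$ spaces meet the sum of their predecessors in dimension at least $j'=\lceil j/4\rceil$. That sum has dimension at most $m/10$. So, by \eqref{eq:spread}, each such event has conditional probability at most
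\[
 q^{j'j}q^{j'm/10}q^{-j'm/2}\le q^{-jm/12}.
\]
The probability in \eqref{eq:holder} is therefore at most $2\cdot4^kq^{-jmk/24}\le q^{-jmk/30}$. Since $jk\ge m/40$, we have $\alpha^{-1}\le q^{jmk/60}$ for small $\eps$, and \eqref{eq:fourier} follows.

Now suppose $j>m/20$. Regard $\xi$ as a form on $E$, and choose subspaces $A,A'$ of dimension $\lfloor m/20\rfloor$ which it pairs nondegenerately. Let $A''$ be a complement to $A+A'$. For each linear $\phi:A''\to A'$, take the element of $H$ which fixes $A+A'$ pointwise and acts as $1+\phi$ on $A''$. These elements send $\xi$ to forms which differ on $A\times A''$. So the orbit of $\xi$ has size at least $q^{m^2/25}$, and \eqref{eq:holder} with $k=1$ gives $|\eta(\xi)|^2\le\alpha^{-2}q^{-m^2/25}$. Again \eqref{eq:fourier} follows for small $\eps$.

There are at most $q^{2jm}$ matrices of rank $j$, so $\sum_{\xi\ne0}|\eta(\xi)|^{360}<1$. By Fourier inversion, $U^+\subseteq B^{2160}$. The same argument applies to $U^-$.

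\smallskip
\emph{Step 3: bounded generation.} If $XX'X=X'XX'=0$, the commutator of the corresponding elements of $U^+$ and $U^-$ is $\operatorname{diag}(1+XX',1-X'X)$. In terms of $3\times3$ matrix units, let $X$ and $X'$ consist of $\lfloor m/3\rfloor$ diagonal blocks $\mathsf e_{13}\pm\mathsf e_{31}$ and $\mathsf e_{32}\pm\mathsf e_{23}$, respectively, with signs according to the type. Then $XX'$ has blocks $\mathsf e_{12}$, and the condition holds.

Outside the linear case, the set of commutators of elements of $U^+$ and $U^-$ therefore contains a conjugacy class of $H$ of support $\lfloor m/3\rfloor$. By Lemma~\ref{lem:class}, $H_1=H$ lies in $B^{O(1)}$. In the linear case omit the terms $\pm\mathsf e_{31}$ and $\pm\mathsf e_{23}$. The commutator then lies in $\SL(E)\times1$, and by symmetry $H_1=\SL(E)\times\SL(E')$ lies in $B^{O(1)}$.

In every case $|U^-H_1U^+|=|U^-||H_1||U^+|\ge|G_1|/(4q)$, so $(U^-H_1U^+)^3=G_1$.
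\end{proof}

\subsection{From a stabilizer to the whole group}

\begin{lemma}\label{lem:finish}
Suppose that $G_{(Z)}\subseteq B_S(L)$, where $Z$ is small and $L\ge n$.
\begin{enumerate}
\item If $gZ\cap Z=Z_0$ for some $g\in B_S(L)$, then $\diam(G,S)=O(L)$.
\item If $\langle S\rangle$ preserves no small subspace other than $Z_0$, then $\diam(G,S)=O(nL)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $H=G_{(Z)}$ and $H'=gHg^{-1}$, and let $(z_i)$ be a basis of $Z$ modulo $Z_0$. Suppose $k\in G$ satisfies $kZ\cap Z=Z_0$. By \eqref{eq:count} we can successively choose vectors $u_i$, independent modulo $Z+gZ$, such that $z_i\mapsto u_i$ is an isometry and
\[
 f(u_i,\cdot)=f(kz_i,\cdot)\text{ on }Z,\qquad f(u_i,\cdot)=f(z_i,\cdot)\text{ on }gZ.
\]
The two conditions are compatible because they agree on $Z\cap gZ=Z_0$. Witt's lemma gives $h'\in H'$ with $h'z_i=u_i$, and $h\in H$ with $hu_i=kz_i$. So $k\in HH'H$. By Lemma~\ref{lem:free}(1), more than half of all $k\in G$ satisfy $kZ\cap Z=Z_0$. Hence $G=(HH'H)^2$.

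(2) For $k\in G$ put $Z(k)=Z\cap k^{-1}Z$. Suppose $v\in Z(k)\setminus Z_0$ is a vector. The span of $Z_0$ and $B_S(j)kv$ grows with $j$ until it is invariant, so $wkv\notin Z$ for some $w\in B_S(n)$. By Lemma~\ref{lem:free}(1) and a union bound, some $h\in H$ satisfies $hku\notin w^{-1}Z$ for all vectors $u\in Z\setminus Z(k)$. As $h$ fixes $kv$, the space $Z(whk)$ is properly contained in $Z(k)$. Starting from $k=1$, we reach $Z(g)=Z_0$ in at most $n$ steps, with $g\in B_S(2nL)$. Now apply (1).
\end{proof}

\section{Diameter of the Cayley graph}\label{sec:diam}

Fix $\eps$ as in Proposition~\ref{prop:dense}, and let $C_1$ be an integer large enough for Propositions~\ref{prop:small} and~\ref{prop:large}. Write $\fpr(g)$ for the proportion of lines of $\F_q^n$ fixed by $g$. An eigenspace of dimension greater than $n/2$ is defined over $\F_q$, so
\begin{equation}\label{eq:fpr}
 \fpr(g)\ge\tfrac12q^{-\supp g}\qquad\text{if }\supp g<n/2.
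\end{equation}

\subsection{One random generator}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The average of $\fpr$ over $\langle S\rangle$ is the reciprocal of the average orbit size. So, by \eqref{eq:fpr}, either hypothesis provides $y\in\langle S\rangle$ with $q^{\supp y}\ge(nq)^{C/4}$.

By Witt's lemma, the small subspaces other than $Z_0$ fall into $(nq)^{O(1)}$ orbits $\Omega$, each of size at least $q^{n/3}$. The expected number of members of $\Omega$ fixed by both $x$ and $y$ is the proportion fixed by $y$. By \eqref{eq:ratio} this is at most $q^{-n/3}+q^{-c_0\supp(y)/3}$. So, for large $C$, with probability at least $1-1/(nq)$ the group $\langle S,x\rangle$ preserves no small subspace other than $Z_0$. By Proposition~\ref{prop:dense} and Lemma~\ref{lem:finish}(2), it remains to find a ball of radius $(n\log q)^{O(1)}$ and size at least $|G|^{1-\eps}$.

\smallskip
\emph{Suppose $q\ge n^{C_1}$.} We use the standard linearized escape argument (see \cite[Section~2]{JM}). By Lemma~\ref{lem:move} there is a subspace $A$ of dimension $201$ with $A\cap yA=0$. So there is a polynomial $P$ of degree at most $201$ in the matrix entries such that $P(y)\ne0$, and such that $P(g)\ne0$ implies $A\cap gA=0$.

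The span of the translates of $P$ by $B_S(j)$ has dimension $n^{O(1)}$, so it is $\langle S\rangle$-invariant for some $j=n^{O(1)}$. Hence $P$ does not vanish identically on $B_S(j)$, and this ball contains an element of support greater than $200$. Proposition~\ref{prop:large} applies, and fails with probability at most $q^{-\eps/10}$.

\smallskip
\emph{Suppose $q<n^{C_1}$}, so that hypothesis (1) holds. Put
\[
 \tau=\Bigl\lceil\sqrt{\log_qn}\Bigr\rceil,\quad\sigma=C_1(\tau^2+\log_qn),\quad M=q^{C_1\tau^2},\quad R=\lceil7M^2q^\sigma\rceil.
\]
Then $R\le(nq)^{O(C_1)}$, so we may assume that the average orbit size is at least $R$. Discarding redundant generators, we may also assume $|S|\le\log_2|G|$.

Consider the lazy random walk generated by $S\cup S^{-1}$ on an orbit $O$ of lines, started at $\omega$. Let $\phi$ be its distribution after $t=8|S|R^4$ steps. The transition operator $\mathcal A$ has spectrum in $[0,1]$, so $\langle(1-\mathcal A)\phi,\phi\rangle\le1/t$ in $\ell^2(O)$. Thus $\phi$ changes by at most $(8|S|/t)^{1/2}=R^{-2}$ along an edge. There are at least $\min(|O|,R)$ points within distance $R$ of $\omega$, so $\phi(\omega)\le1/|O|+2/R$.

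Let $a,a'\in G$ be the results of independent walks of length $t/2$. Averaging the last bound over all lines gives $\E\fpr(a^{-1}a')\le3/R$. By \eqref{eq:fpr},
\[
 \P(\supp(a^{-1}a')<\sigma)\le6q^\sigma/R<M^{-2}.
\]
Hence $B_S(t)$ contains a $\sigma$-separated set of size $M$, and $t=n^{O(1)}$. Proposition~\ref{prop:small} applies, and fails with probability at most $q^{-\tau}\le e^{-\sqrt{\log n\log q}}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:any}]
In bounded rank use \cite{BGT,PS}. Otherwise lift $S$ to a generating set of $\SCl_n(q)$. This group has at most three orbits on lines, so hypothesis (1) of Theorem~\ref{thm:main} holds once $n$ exceeds an absolute constant.
\end{proof}

\subsection{Two random generators}

\begin{proof}[Proof of Corollary~\ref{cor:pair}]
By \cite{BH,BGGT} and the classification of finite simple groups, it suffices to consider $G=\SCl_n(q)$ with $n$ larger than an absolute constant. We check that $S=\{y\}$ almost surely satisfies a hypothesis of Theorem~\ref{thm:main}. At most $q^{2Cn+1}$ elements have support less than $C$, which deals with $q\ge n^C$. So assume $q<n^C$, whence $n\to\infty$.

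Larsen and Shalev \cite[Proposition~3.4]{LaSh} proved that, for every $\delta>0$, the characteristic polynomial of $y$ has $O_\delta(\log n)$ irreducible factors, counted with multiplicity, with probability at least $1-\delta$. So almost surely it has an irreducible factor of degree at least $\sqrt n$.

A given irreducible polynomial $P$ of degree $d\ge\sqrt n$ is a factor with probability $O(q^{1-d/2})$. Indeed, if it is a factor then $y$ has a minimal invariant subspace in $\F_q^n$ with characteristic polynomial $P$. This subspace is nondegenerate or totally singular (in the linear case, give $\F_q^n$ the zero form). There are $O(1)$ orbits of such $d$-dimensional subspaces.

In each orbit, the expected number of invariant subspaces with characteristic polynomial $P$ is the proportion of elements with that characteristic polynomial in the group induced on a subspace by its stabilizer. This group has index $O(q)$ in the full isometry group of the subspace. In the latter, such elements form at most one conjugacy class, with centralizer of order $q^d-1$ or $q^{d/2}+1$ \cite{Wall}. This gives the stated bound.

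Let $R=2(nq)^C$. Only $n^{O(1)}$ elements of $\overline{\F}_q^\times$ have order less than $R$ modulo $\F_q^\times$. So almost surely the characteristic polynomial of $y$ has an irreducible factor $P$ of degree $d\ge\sqrt n$ whose roots have order at least $R$ modulo $\F_q^\times$. The $\langle y\rangle$-module $\F_q^n$ has a quotient $\F_q[\xi]/(P)$, and every line with nonzero image there has an orbit of size at least $R$. The other lines have proportion at most $q^{-d}$. Hence the average orbit size is at least $(1/R+q^{-d})^{-1}\ge(nq)^C$.
\end{proof}

\subsection{The sharp power of $n$}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
The set $Y=\{y^j:0\le j<M\}$ is $0.99n$-separated. By Propositions~\ref{prop:small} and~\ref{prop:dense}, with probability at least $1-q^{-\tau}$ there is a small $Z$ with $G_{(Z)}\subseteq B_{Y\cup\{x\}}(O(n^2))$. We will show that, with probability at least $1-q^{-n/3}$, every small $Z$ satisfies $gZ\cap Z=Z_0$ for some $g\in B_{Y\cup\{x\}}(O(n^2\log q))$. Lemma~\ref{lem:finish}(1) then bounds $\diam(G,\{x,y\})$ by $O(Mn^2\log q)\le M^2n^2$.

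Let $\ell=\lfloor n/1000\rfloor$, and let $w=xa_\ell\cdots xa_1x$ with the $a_t\in Y$ uniform and independent. Given $x$, let $p(v)$ be the probability that two independent such words agree at the vector $v$. We claim that
\[
 \E_x\,p(v_1)p(v_2)\le q^{-1.9n}
\]
whenever $v_1,v_2$ are independent modulo $Z_0$.

To see this, choose a pair of words for each $v_i$. The two words coincide with probability $M^{-\ell}\le q^{-n}$. Reserve $v_1$ and $v_2$, and follow each pair of distinct words as in the proof of \eqref{eq:collide}. At the output $u$ where the two words branch, reserve both $au$ and $a'u$, abandoning the index if this would create a linear dependence. The span of $Z_0$ and the reserved vectors has dimension at most $n/200$, and nontrivial combinations of $a$ and $a'$ have kernels of dimension at most $0.01n+2$. By Lemma~\ref{lem:free}(1), each index is abandoned with conditional probability at most $q^{-0.97n}$. Distinct words can agree at $v_i$ only if $i$ is abandoned, which proves the claim.

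Let $\mathcal X$ be the set of vectors $v$ with $(y-\lambda)v\in Z_0$ for some $\lambda\in\F_q$, so that $|\mathcal X|\le q^{n/50}$. By the claim, Lemma~\ref{lem:free}(1), and union bounds, the following hold with probability at least $1-q^{-n/3}$:
\begin{itemize}
\item $\min(p(v),p(yv))\le q^{-n/5}$ for every vector $v\notin\mathcal X$;
\item $xv\notin\mathcal X$ for every $v\in\mathcal X\setminus Z_0$.
\end{itemize}
Fix such an $x$. For every vector $v\notin Z_0$ there is then $b\in\{1,y,x,yx\}$ with $p(bv)\le q^{-n/5}$. For this $b$, the vector $wbv$ takes no value with probability more than $q^{-n/10}$.

Let $g$ be a product of $J=\lceil n\log q\rceil$ independent factors $wb$, with $b$ uniform in $\{1,y,x,yx\}$. Conditioning on the first factor whose $b$ suits the current vector, we obtain
\[
 \P(gv=v')\le(3/4)^J+q^{-n/10}\le2q^{-n/10}
\]
for all vectors $v\notin Z_0$ and $v'$. A small $Z$ contains at most $q^{n/50}$ pairs $(v,v')$, so some value of $g$ satisfies $gZ\cap Z=Z_0$.
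\end{proof}

\end{document}
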